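\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\title[Strong maximum principle for stationary hypersurfaces]{A sharp strong maximum principle for singular stationary hypersurfaces of elliptic integrands}
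\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a strong maximum principle for two $n$-dimensional hypersurfaces that are stationary for a parametric elliptic functional and may both be singular where they meet. If one of them has locally finite area, then their intersection is empty or has positive $(n-1)$-dimensional Hausdorff measure. No minimizing property, monotonicity formula, or density bound is required, and the result extends to closed sets satisfying curvature inequalities in the viscosity sense. For Riemannian area, the finiteness assumption is unnecessary. Applications include connectedness of the regular set, an intersection property for anisotropic cones, and minimal laminations.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

The strong maximum principle asserts that two minimal hypersurfaces cannot touch unless they coincide. At smooth points it follows from Hopf's lemma, and the difficulty lies in contact at singular points. Simon \cite{Si87} proved the principle for area-minimizing hypersurfaces. Solomon and White \cite{SW89} proved it for a stationary varifold touching a smooth stationary hypersurface. Ilmanen \cite{Il96} allowed both hypersurfaces, of dimension $n$, to be singular and merely stationary, and showed that they are disjoint if their intersection is $\Hm^{n-2}$-null. Wickramasekera \cite{Wi14a,Wi14b} replaced $\Hm^{n-2}$ by the optimal measure $\Hm^{n-1}$ for stationary integral varifolds, as a consequence of his regularity theory for stable varifolds.

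The theorem of Solomon and White holds for every even parametric elliptic functional. The other results concern area and rely on the monotonicity formula, which is not available for general integrands \cite{Al74}. In the anisotropic setting, De Philippis, De Rosa, and Hirsch \cite{DDH19} extended White's theory of closed sets with bounded mean curvature \cite{Wh16}. Comparisons between a minimizer and a half-space appear in \cite{DM15,NR26,Ya26}. In these comparison results one of the two hypersurfaces is smooth. To our knowledge, it has remained open even whether two stationary hypersurfaces of a general elliptic functional can meet in a single point at which both are singular.

We combine two ideas to answer this question.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Intermediate hypersurfaces.} Simon \cite{Si87} linearized the gap between two hypersurfaces and obtained a positive Jacobi field. Ilmanen \cite{Il96} reached stationary hypersurfaces by first inserting stable ones between them.
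\item \emph{Positivity across a thin boundary layer.} Following Safonov \cite{Sa10} and De Silva and Savin \cite{DS20}, Hara \cite{Ha26} proved boundary comparison without prescribing a boundary condition. Interior estimates give a lower bound outside a boundary layer of small measure. An upper-contraction property (UC) for negative parts then carries the bound through the layer; see \cite[Lemma~5.6 and Proposition~5.9]{Ha26}.
\end{enumerate}

Our main results are a separation theorem across $\Hm^{n-1}$-null sets (Theorem~\ref{thm:separation}) and the resulting strong maximum principle (Theorem~\ref{thm:smp}). For varifolds they give the following statement. \emph{Let $V_1,V_2$ be $n$-varifolds in an open subset of $\R^{n+1}$, stationary for a smooth even elliptic integrand, and let $\spt V_1$ have locally finite $\Hm^n$-measure. Then}
\[
 \Hm^{n-1}(\spt V_1\cap\spt V_2)=0
 \quad\Longrightarrow\quad
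 \spt V_1\cap\spt V_2=\varnothing .
\]
For Riemannian area we need no finiteness assumption. This extends Wickramasekera's theorem from integral varifolds to arbitrary varifolds and to White's closed sets, without using his regularity theory. We do not know whether the finiteness assumption can be removed for other integrands.

The proof inserts a whole one-parameter family of hypersurfaces between the given ones. We regard the regular part of a member of this family as a domain whose boundary lies in its singular set and the contact set $Z$, and we apply Hara's scheme to its Jacobi field $w$. The theorems of \cite{Ha26} cannot be quoted, since this domain is not known to be uniform or doubling. The new step is the verification of (UC) at $Z$. The integral of $w$ over the family is bounded by ambient volume, and $Z$ admits ambient cutoffs that are small in $W^{2,1}$. Consequently, $w$ has no flux into $Z$ on almost every member of the family.

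Section~\ref{sec:ambient} fixes the setting. Section~\ref{sec:geometry} constructs the family, and Section~\ref{sec:interior} studies its Jacobi fields. The main theorems are stated and proved in Section~\ref{sec:boundary}, using two boundary estimates established in Section~\ref{sec:verify}. Sections~\ref{sec:examples} and~\ref{sec:limits} contain applications and counterexamples.

\section{Elliptic integrands and barriers}\label{sec:ambient}

Let $n\ge2$, let $\Omega\subset\R^{n+1}$ be open, and let $g\in C^\infty(\Omega)$. The integrand $\Phi(x,p)$ is smooth and positive on $\Omega\times(\R^{n+1}\setminus\{0\})$ and positively homogeneous of degree one in $p$. We assume that $\Phi_{pp}(x,p)$ is positive definite on $p^\perp$. Homogeneity and convexity give
\[
 \Phi_{pp}(x,p)p=0,\qquad \Phi_p(x,p)\cdot p=\Phi(x,p),\qquad
 \Phi_p(x,p)\cdot q\le\Phi(x,q).
\]
We call $\Phi$ \emph{even} if $\Phi(x,-p)=\Phi(x,p)$, and \emph{Riemannian} if it is the area integrand of a smooth metric on $\Omega$. Ambient derivatives are denoted by $D$, and $B_r=B(0,r)$. Where $D\varphi\ne0$, put
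\[
 H[\varphi]=\dv\bigl(\Phi_p(x,D\varphi)\bigr)
 =\tr\bigl(\Phi_{pp}(x,D\varphi)D^2\varphi\bigr)+\tr\Phi_{xp}(x,D\varphi).
\]
This is the $\Phi$-mean curvature of the sublevel sets of $\varphi$.

\begin{definition}[Barriers]\label{def:barrier}
Let $U\subset\Omega$ be open. A relatively closed set $M\subset U$ is a \emph{lower barrier} in $U$ if $H[\varphi](y)\le g(y)$ whenever $\varphi$ is $C^2$ near $y\in M$, $D\varphi(y)\ne0$, and $\varphi|_M$ has a local maximum at $y$. It is an \emph{upper barrier} if $H[\varphi](y)\ge g(y)$ at every such local minimum.
\end{definition}

This is a one-sided form of the definitions in \cite{Wh16,DDH19}. Replacing $(\Phi(x,p),g)$ by $(\Phi(x,-p),-g)$ exchanges lower and upper barriers. We refer to this as \emph{reflection}.

For a set $E$ of locally finite perimeter with outer normal $\nu_E$, write
$P_\Phi(E;U)=\int_{\partial^*E\cap U}\Phi(x,\nu_E)\,d\Hm^n$. We call $E$ a \emph{$g$-minimizer} in $U$ if no modification compactly contained in $U$ lowers $P_\Phi(E;\cdot)-\int_Eg$. Its boundary is understood as the support of $|D\mathbf 1_E|$, and inclusions between such sets hold up to null sets. We use three classical facts \cite{SSA77,SS82,Bo82}; see also \cite[Sections~1.2 and~2]{DM15}.
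\begin{enumerate}[label=(M\arabic*)]
\item The boundary of a $g$-minimizer in $U$ is the disjoint union of a smooth hypersurface of $\Phi$-mean curvature $g$ and a relatively closed singular set $S$ with $\Hm^{n-2}(S)=0$. Locally uniformly in $U$, its area in a ball of radius $r$ is at most $Cr^n$.
\item If $E_i$ are $g_i$-minimizers in open sets exhausting $U$, and $g_i\to g$ in $C^\infty_{\rm loc}$, then a subsequence converges in $L^1_{\rm loc}(U)$ to a $g$-minimizer $E$.
\item Along such a subsequence, near each compact subset of the smooth part of $\partial E$, the boundaries $\partial E_i$ are eventually normal graphs over $\partial E$ of functions tending smoothly to zero.
\end{enumerate}

\section{Geometric consequences of the barrier inequalities}\label{sec:geometry}

\subsection{Functions adapted to null sets}
The first lemma is a variant of the cutoff construction of Harvey and Polking \cite{HP70}.

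\begin{lemma}[Second-order cutoffs]\label{lem:cutoff}
Let $K\subset\R^{n+1}$ be compact with $\Hm^{n-1}(K)=0$. There are $\eta_j\in C^\infty(\R^{n+1};[0,1])$ such that $\eta_j=0$ near $K$, $\eta_j=1$ where $\dist(\cdot,K)>1/j$, and
\[
 f_j:=|D\eta_j|+|D\eta_j|^2+|D^2\eta_j|
 \quad\text{satisfies}\quad \int f_j\,dx\le2^{-j}.
\]
\end{lemma}
\begin{proof}
Cover $K$ by finitely many balls $B(z_i,r_i)$ centered on $K$, with $\sum r_i^{n-1}$ as small as we please. Let $u_i\ge0$ be a standard bump function equal to one on $B(z_i,r_i)$ and supported in $B(z_i,2r_i)$. For $u=\sum u_i$ we have $\int(|Du|+|D^2u|)\le C\sum r_i^{n-1}$, and
\[
 \int_{\{u<1\}}|Du|^2=-\int\min\{u,1\}\,\Delta u\le C\sum r_i^{n-1}.
\]
Take $\eta_j=\gamma(u)$, where $\gamma:\R\to[0,1]$ is a fixed smooth function with $\gamma(0)=1$ and $\gamma=0$ on $[1,\infty)$.
\end{proof}

\begin{lemma}[Convex functions with large tangential trace]\label{lem:convex}
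Let $K\subset\R^{n+1}$ be compact with $\Hm^n(K)=0$, and let $\Lambda>0$. There is a smooth convex function $\phi$ with $\phi(0)=0$ and $|D\phi|\le1$ such that, on a neighborhood of $K$, the trace of $D^2\phi$ over every hyperplane is at least $\Lambda$.
\end{lemma}
\begin{proof}
Let $\pi_i:\R^{n+1}\to\R^n$ omit the $i$th coordinate. The compact set $\pi_i(K)$ has a bounded open neighborhood $U$ of arbitrarily small measure. Let $u_i$ be the Brenier potential transporting normalized Lebesgue measure on $U$ to that on the unit ball $B^n$. It is a convex $1$-Lipschitz function on $\R^n$, and $\det D^2u_i=|B^n|/|U|$ almost everywhere in $U$ \cite{Br91,Mc97}. By the arithmetic--geometric mean inequality, its distributional Laplacian is at least $n(|B^n|/|U|)^{1/n}$ in $U$. Taking $|U|$ small and mollifying, we may assume that $u_i$ is smooth and that $\Delta u_i\ge(n+1)^2\Lambda$ near $\pi_i(K)$.

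Set $\phi=(n+1)^{-1}\sum_iu_i\circ\pi_i$, up to an additive constant. Given a unit vector $\nu$, choose $i$ with $\nu_i^2\ge1/(n+1)$. The matrix $Q=D^2(u_i\circ\pi_i)$ is nonnegative and annihilates $e_i$, so $Q\nu\cdot\nu\le(1-\nu_i^2)\tr Q$. Its trace over $\nu^\perp$ is therefore at least $(n+1)\Lambda$ near $K$. The other summands are convex.
\end{proof}

\subsection{A separating family}\label{sec:family}
We fix the following data for this subsection and for Sections~\ref{sec:interior}, \ref{sec:positivity}, and~\ref{sec:verify}. The set $Z\subset\Omega$ is relatively closed with $\Hm^{n-1}(Z)=0$. The sets $M$ and $N$ are disjoint, and are a lower and an upper barrier in $\Omega\setminus Z$, respectively. We assume that $\overline{B_4}\subset\Omega$ and that both $M$ and $N$ meet $B_1$. Put $G=B_3\setminus Z$.

Let $d_M$, $d_N$, and $d_Z$ be the distances to the compact sets
\[
 (M\cup Z)\cap\overline{B_4},\qquad (N\cup Z)\cap\overline{B_4},\qquad Z\cap\overline{B_4}.
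\]
Choose smooth functions $b_M,b_N\ge0$ whose zero sets are exactly $\{d_M=0\}$ and $\{d_N=0\}$. For $t\in I=(1/3,2/3)$ define
\[
 g_t=g+tb_N-(1-t)b_M,\qquad b=\partial_tg_t=b_M+b_N.
\]
Then $b>0$ in $G$, $g_t>g$ on $M\cap G$, and $g_t<g$ on $N\cap G$.

The next lemma uses the doubling of variables from the theory of viscosity solutions \cite{CIL92}.

\begin{lemma}[Distance from a barrier]\label{lem:distance}
Let $x\in G$ satisfy $0<d:=d_M(x)<\min\{1,d_Z(x)\}$. Suppose that $d_M$ has a second-order Taylor expansion at $x$, with gradient $\nu$ and Hessian $Q$. Then, for $|q|\le1/2$,
\[
 \tr\bigl(\Phi_{pp}(x,\nu+q)Q\bigr)+\tr\Phi_{xp}(x,\nu+q)
 \le g(x)+C\bigl(d+|q|^2/d\bigr),
\]
where $C$ depends only on $n$, $\Phi$, and $g$.
\end{lemma}
\begin{proof}
The nearest point $y=x-d\nu$ belongs to $M\cap B_4$. Choose a rotation $R$ taking $\nu$ to $(\nu+q)/|\nu+q|$ with $|R-\mathrm{Id}|\le C|q|$. The matrices $a_0=\Phi_{pp}(y,\nu)$ and $a_1=R^t\Phi_{pp}(x,\nu+q)R$ annihilate $\nu$, are uniformly positive on $\nu^\perp$, and differ by at most $C(d+|q|)$. Hence
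$T=R(a_1+\nu\otimes\nu)^{1/2}(a_0+\nu\otimes\nu)^{-1/2}$ satisfies
\[
 Ta_0T^t=\Phi_{pp}(x,\nu+q),\qquad |T-\mathrm{Id}|\le C(d+|q|).
\]
For small $h$ with $y+h\in M$,
\[
 d_M(x+Th)\le|d\nu+Th-h|\le d+\nu\cdot(Th-h)+\frac{|Th-h|^2}{2d}.
\]
Expand the left-hand side. For each $\varepsilon>0$, the polynomial
\[
 y+h\longmapsto\nu\cdot h+\tfrac12QTh\cdot Th-\frac{|Th-h|^2}{2d}-\varepsilon|h|^2
\]
then has a local maximum on $M$ at $y$. The barrier inequality, with $\varepsilon\downarrow0$, gives
\[
 \tr(Ta_0T^tQ)+\tr\Phi_{xp}(y,\nu)\le g(y)+C(d+|q|)^2/d.
\]
Replacing $(y,\nu)$ by $(x,\nu+q)$ in the lower-order terms costs at most $C(d+|q|)\le C(d+|q|)^2/d$.
\end{proof}

\begin{proposition}[Separating family]\label{prop:family}
There are sets $E_t\subset G$, $t\in I$, and open sets $G_M\supset M\cap G$, $G_N\supset N\cap G$, and $G'$ with $G=G_M\cup G_N\cup G'$, having the following properties.
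\begin{enumerate}[label=(\roman*)]
\item $G_M\subset E_t$, $G_N\cap E_t=\varnothing$, and $E_t$ is a $g_t$-minimizer in $G'$.
\item $E_s\subset E_t$ for $s<t$.
\item If $\Hm^n(M\cap B_3)<\infty$, then every $E_t$ has finite perimeter in $G$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. Thickening the barriers.}
Cover $M\cap G$ by a family of open balls, locally finite in $G$, whose closures lie in $G\setminus N$. Let $O$ be their union. If $\Hm^n(M\cap B_3)<\infty$, we arrange that $O$ has finite perimeter in $G$. To do so, for each closed Whitney cube $W_i$ of $G$, cover $M\cap W_i$ by finitely many sufficiently small balls whose radii satisfy $\sum r^n\le C\Hm^n(M\cap W_i)+2^{-i}$.

The disjoint open sets
\[
 O_M=O\cap\{b_N>4b_M\},\qquad O_N=(G\setminus\overline O)\cap\{b_M>4b_N\}
\]
contain $M\cap G$ and $N\cap G$. For all $t\in I$ we have $g_t\ge g+b/8$ on $O_M$ and $g_t\le g-b/8$ on $O_N$. Since $d_M>0$ on the relatively closed set $G\setminus O_M$, and similarly for $N$, there is a continuous $\omega:G\to(0,1/8)$ such that, in $G$,
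\[
 4\omega<d_Z,\quad C_1\omega<b/8,\quad
 \{d_M<4\omega\}\subset O_M,\quad\{d_N<4\omega\}\subset O_N.
\]
Here $C_1=C_1(n,\Phi,g)$ is the constant in \eqref{eq:calibration} below and in its reflected version. A smooth partition of unity with sufficiently small positive coefficients gives $\sigma>0$ on $G$ such that $\delta=\sigma^2$ satisfies
\[
 \delta+|D\delta|^2/\delta+|D^2\delta|\le\omega .
\]
In particular, $|D\delta|\le\omega$. Thickening by such a variable radius is a device of Caffarelli \cite{Ca87}.

On $W=\{x\in G:\delta/2<d_M<4\delta\}$, the function $\rho=\log(d_M/\delta)$ is locally semiconcave. At almost every point, in the notation of Lemma~\ref{lem:distance} and with $q=-(d/\delta)D\delta$,
\[
 D\rho=\frac{\nu+q}{d},\qquad
 D^2\rho=\frac{Q-(d/\delta)D^2\delta}{d}+\frac{q\otimes q-\nu\otimes\nu}{d^2}.
\]
Here $|q|\le1/2$ and $|D\rho|\ge1$. The last term does not contribute to $H[\rho]$, because $\Phi_{pp}(x,\nu+q)$ annihilates $\nu+q$. Lemma~\ref{lem:distance} therefore gives the pointwise bound
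\begin{equation}\label{eq:calibration}
 H[\rho]\le g+C_1\omega<g_t\qquad\text{almost everywhere in }W.
\end{equation}

\emph{Step 2. An obstacle problem without contact.}
Let $U\Subset G$ be open. By the direct method, there is a minimizer $E=E_t^U$ of
$P_\Phi(E;\overline U)-\int_{E\cap U}g_t$ among subsets of $G$ that agree with $O$ outside $U$ and satisfy
\[
 \{d_M<\delta\}\subset E\subset\{d_N\ge\delta\}.
\]
The set $O$ is itself a competitor. We claim that $\{d_M<3\delta\}\subset E$.

Put $v=\min\{1,\log^+(3\delta/d_M)\}$ and $h=v\mathbf 1_{G\setminus E}$. The function $v$ is locally Lipschitz in $G$, and $h$ is supported in the compact set $\overline U\cap\{\delta\le d_M\le3\delta\}\subset W$. Almost every superlevel set of $\mathbf 1_E+h$ at a level in $(0,1)$ is a competitor. The coarea formula thus yields
\begin{equation}\label{eq:coarea}
 \int hg_t\,dx\le\int_{G\setminus E}\Phi(x,-Dv)\,dx-\int_{\partial^*E}v\,\Phi(x,\nu_E)\,d\Hm^n.
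\end{equation}
Choose a smooth convex function $\beta$ with $\beta'=0$ near $0$ and $\beta'(\Phi(x,p))=1$ for $x\in B_3$ and $|p|\ge1/2$. Then $\beta\circ\Phi$ is smooth, and convex in $p$. Let $\rho_\varepsilon$ be the mollifications of $\rho$, and put $X_\varepsilon=(\beta\circ\Phi)_p(x,D\rho_\varepsilon)$ near $\spt h$. Since $X_\varepsilon\cdot\nu_E\le\Phi(x,\nu_E)$, integration by parts gives
\[
 \int h\dv X_\varepsilon\,dx\ge-\int_{G\setminus E}X_\varepsilon\cdot Dv\,dx-\int_{\partial^*E}v\,\Phi(x,\nu_E)\,d\Hm^n.
\]
Because $-Dv$ is a nonnegative multiple of $D\rho$, the right-hand side converges to that of \eqref{eq:coarea}. By semiconcavity, $\dv X_\varepsilon$ is uniformly bounded above on $\spt h$ and converges to $H[\rho]$ almost everywhere. Fatou's lemma gives $\int hg_t\le\int hH[\rho]$. Hence $h=0$ by \eqref{eq:calibration}, which proves the claim. By reflection, $E\cap\{d_N<3\delta\}=\varnothing$.

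\emph{Step 3. Exhaustion.}
Within $G$, define
\[
 G_M=\{d_M<3\delta\},\quad G_N=\{d_N<3\delta\},\quad G'=\{d_M>\delta,\ d_N>\delta\}.
\]
Then $E_t^U$ is a $g_t$-minimizer in $U\cap G'$. For $s<t$, compare $E_s^U$ with $E_s^U\cap E_t^U$, and $E_t^U$ with $E_s^U\cup E_t^U$. Submodularity of $P_\Phi$ gives $\int_{E_s^U\setminus E_t^U}(t-s)b\le0$, so $E_s^U\subset E_t^U$. Comparison with $O$ gives
\[
 P_\Phi(E_t^U;U)\le P_\Phi(O;G)+\int_{B_3}|g_t|.
\]
Let $U$ exhaust $G$. By (M2) and a diagonal argument, we obtain ordered limits $E_t$ for rational $t$. For irrational $t$, let $E_t$ be the union of the $E_s$ with rational $s<t$, and use (M2) again. Lower semicontinuity gives (iii).
\end{proof}

\section{Jacobi fields and interior estimates}\label{sec:interior}

Let $\Sigma_t$ and $S_t$ be the smooth and singular parts of $\partial E_t\cap G$. On $\Sigma_t$, write $\nu$ for the outer normal, $\nabla$ for the tangential gradient, and $A=\nabla\nu$. Put
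\[
 a=\Phi_{pp}(x,\nu),\qquad Lw=\dv_{\Sigma_t}(a\nabla w).
\]
The tensor $a$ is uniformly elliptic on $\Sigma_t$, and $|\nabla a|\le C(1+|A|)$. Integrals over $\Sigma_t$ are taken with respect to $\Hm^n$. From now on, constants may also depend on $b_M$ and $b_N$.

Take $\eta_j$ and $f_j$ from Lemma~\ref{lem:cutoff} for $K=Z\cap\overline{B_4}$. Let $\mathcal F_0$ be a countable family of nonnegative functions in $C_c(B_1\setminus Z)$ such that every nonnegative function in $C_c(B_1\setminus Z)$ is a uniform limit of members of $\mathcal F_0$ with supports in a common compact subset of $B_1\setminus Z$. For $f\in\mathcal F=\mathcal F_0\cup\{1,f_1,f_2,\ldots\}$ put $m_f(t)=\int_{E_t}f\,dx$. This function is nondecreasing, and
\begin{equation}\label{eq:volume}
 \int_Im_f'(t)\,dt\le\int_Gf\,dx.
\end{equation}
Call $t$ \emph{good} if every $m_f$ has a finite derivative at $t$ and $m_{f_j}'(t)\to0$ as $j\to\infty$. Since $\sum_j\int f_j<\infty$, almost every $t\in I$ is good.

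\begin{lemma}[Jacobi fields controlled by volume]\label{lem:jacobi}
There are $c_0,C_0>0$ with the following property. For each good $t$, there is a smooth function $w>0$ on $\Sigma_t$ such that
\begin{align}
 -Lw&\ge(c_0|A|^2-C_0)w,\label{eq:super}\\
 \int_{\Sigma_t}wf&\le m_f'(t)\qquad(f\in\mathcal F).\label{eq:wvolume}
\end{align}
In particular,
\begin{equation}\label{eq:noflux}
 \lim_{j\to\infty}\int_{\Sigma_t}wf_j=0.
\end{equation}
\end{lemma}
\begin{proof}
As $s\downarrow t$, we have $|E_s\setminus E_t|=O(s-t)$. By (M3), over each compact subset of $\Sigma_t$, the boundary of $E_s$ is the normal graph of a function $h_s\ge0$, and $h_s\to0$ smoothly. The region between $\Sigma_t$ and this graph lies in $E_s\setminus E_t$. Hence $h_s/(s-t)$ is bounded in $L^1_{\rm loc}(\Sigma_t)$.

Subtracting the two curvature equations gives
\[
 J_sh_s=(s-t)\,b(x+h_s\nu).
\]
Here $J_s$ is a linear elliptic operator whose coefficients converge smoothly to those of the linearization $J$ of the equation for $\Sigma_t$. By interior estimates, a subsequence of $h_s/(s-t)$ converges smoothly on compact sets to a solution $w\ge0$ of $Jw=b$. Integrate $f$ over the region between the graphs, divide by $s-t$, and pass to the limit. Exhausting $\Sigma_t$ then gives \eqref{eq:wvolume}.

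Under a variation with velocity $w\nu$, the normal changes by $-\nabla w$, and the tangential part of $A$ changes by $-\nabla^2w-wA^2$. Differentiating $\tr(\Phi_{pp}A)+\tr\Phi_{xp}-g_t$ gives
\[
 Jw=-Lw-\tr(aA^2)w+\kappa w,\qquad|\kappa|\le C(1+|A|).
\]
Indeed, the terms containing $\nabla w$ are exactly the first-order terms of $-Lw$, and $\kappa$ collects the derivatives with respect to $x$ in the direction $\nu$. Since $b>0$, ellipticity and Young's inequality give \eqref{eq:super}. At a zero of $w$ we would have $Jw=-Lw\le0<b$. Thus $w>0$.
\end{proof}

Fix a good $t$, and abbreviate $\Sigma=\Sigma_t$ and $S=S_t$. The derivation of a Sobolev inequality from stability in part (ii) below is familiar from the theory of anisotropic stable hypersurfaces; compare \cite{Wn05}.

\begin{lemma}[Integral estimates]\label{lem:integral}
\mbox{}
\begin{enumerate}[label=(\roman*)]
\item For each compact $K\subset G$, there are Lipschitz functions $0\le\xi_i\le1$, vanishing near $S\cap K$ and equal to one where $\dist(\cdot,S)>1/i$, with $\int_\Sigma|\nabla\xi_i|^2\to0$.
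\item For every Lipschitz function $u$ with compact support in $\Sigma$,
\begin{align}
 \int_\Sigma(|A|^2+|\nabla\log w|^2)u^2&\le C\int_\Sigma(|\nabla u|^2+u^2),\label{eq:stability}\\
 \Bigl(\int_\Sigma|u|^{\frac{2n}{n-1}}\Bigr)^{\frac{n-1}n}&\le C\|u\|_2\bigl(\|\nabla u\|_2+\|u\|_2\bigr).\label{eq:sobolev}
\end{align}
Moreover, $|A|$ and $|\nabla\log w|$ belong to $L^2(\Sigma\cap K)$ for each compact $K\subset G$.
\item Let $Y\in L^2(\Sigma)$ be a locally Lipschitz tangent field vanishing outside a compact subset of $G$. If $\dv_\Sigma Y$ is bounded above by an integrable function, then it is integrable and $\int_\Sigma\dv_\Sigma Y=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $S\cap K$ is nonempty, cover it by finitely many balls with $\sum r^{n-2}$ small. Take the minimum of the corresponding radial cutoffs, and use the area bound in (M1).

(ii) Multiplying \eqref{eq:super} by $u^2/w$ and integrating gives
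\[
 \int_\Sigma(c_0|A|^2-C_0)u^2\le\int_\Sigma\bigl(2u\,a\nabla\log w\cdot\nabla u-u^2a\nabla\log w\cdot\nabla\log w\bigr),
\]
which implies \eqref{eq:stability}. The Michael--Simon inequality \cite{MS73} states that
$\|v\|_{n/(n-1)}\le C(n)\int_\Sigma(|\nabla v|+|\tr A|\,|v|)$ for compactly supported Lipschitz $v$ on any smooth hypersurface. Take $v=u^2$, and use the Cauchy--Schwarz inequality and \eqref{eq:stability}, to obtain \eqref{eq:sobolev}. The last assertion follows from \eqref{eq:stability} with $u=\zeta\xi_i$, where $\zeta\in C_c^\infty(G)$.

(iii) We have $\int\xi_i\dv_\Sigma Y=-\int Y\cdot\nabla\xi_i\to0$. Fatou's lemma gives integrability, and dominated convergence gives the identity.
\end{proof}

\begin{definition}[Admissible balls]
A ball $B\Subset B_3$ is \emph{admissible} if $\Hm^n(\Sigma\cap B)<\infty$ and there are locally Lipschitz functions $\chi_j:\Sigma\to[0,1]$ such that $\spt\chi_j\cap\overline B$ is compact in $\Sigma$, $\chi_j\to1$ pointwise on $\Sigma\cap B$, and $\int_{\Sigma\cap B}|\nabla\chi_j|^2\to0$.
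\end{definition}

By Lemma~\ref{lem:integral}(i), every ball $B\Subset G$ is admissible. The next lemma is the form of Hara's property (UC) that we need: if $(w-k)_-$ vanishes outside a set of small measure, then its upper bound $k$ is halved in a smaller ball.

\begin{lemma}[Upper contraction]\label{lem:UC}
There is $\varepsilon_0>0$ such that, for every admissible ball $B(x,R)$ and every $k>0$,
\begin{equation}\label{eq:UC}
 \Hm^n\bigl(\Sigma\cap B(x,R)\cap\{w<k\}\bigr)\le\varepsilon_0R^n
 \ \Longrightarrow\
 \sup_{\Sigma\cap B(x,R/2)}(w-k)_-\le\frac k2.\tag{UC}
\end{equation}
\end{lemma}
\begin{proof}
We use De Giorgi's iteration. Let $0<l\le k$ and $v=(w-l)_-$. Take $\zeta\in C_c^\infty(B(x,R);[0,1])$, and let $m$ be the area of $\{v\zeta>0\}$. Testing $-Lw\ge-C_0w$ with $v\zeta^2\chi_j^2$ gives
\[
 \int_\Sigma|\nabla(v\zeta\chi_j)|^2\le Ck^2(1+\|D\zeta\|_\infty^2)m+Ck^2\int_{\Sigma\cap B(x,R)}|\nabla\chi_j|^2.
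\]
Insert this in \eqref{eq:sobolev} and let $j\to\infty$. Then
\[
 \Bigl(\int_\Sigma(v\zeta)^{\frac{2n}{n-1}}\Bigr)^{\frac{n-1}n}\le Ck^2(1+\|D\zeta\|_\infty)m.
\]
Put $l_i=k(1+2^{-i})/2$, $R_i=R(1+2^{-i})/2$, and
\[
 y_i=R^{-n}\Hm^n\bigl(\Sigma\cap B(x,R_i)\cap\{w<l_i\}\bigr).
\]
Choose $l=l_i$ and a cutoff between $B(x,R_{i+1})$ and $B(x,R_i)$. Since $R<3$, we obtain $y_{i+1}^{(n-1)/n}\le C8^iy_i$. If $y_0$ is sufficiently small, then $y_i\to0$. Thus $w\ge k/2$ on $\Sigma\cap B(x,R/2)$.
\end{proof}

\section{Boundary positivity and separation of barriers}\label{sec:boundary}

\subsection{Hypotheses and main results}
For a pair of sets $M,N\subset\Omega$, we consider two alternative hypotheses.
\begin{enumerate}
\item[(F)] At least one of $M$ and $N$ has finite $\Hm^n$-measure in every compact subset of $\Omega$.
\item[(R)] The integrand $\Phi$ is Riemannian.
\end{enumerate}

\begin{theorem}[Separation across a null set]\label{thm:separation}
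Let $Z\subset\Omega$ be relatively closed with $\Hm^{n-1}(Z)=0$. Let $M$ be a lower barrier and $N$ an upper barrier in $\Omega\setminus Z$, with $M\cap N=\varnothing$. If (F) or (R) holds, then
\[
 \overline M\cap\overline N\cap\Omega=\varnothing.
\]
\end{theorem}

No curvature inequality is imposed at points of $Z$, and $\Phi$ need not be even.

\begin{theorem}[Strong maximum principle]\label{thm:smp}
Let $M$ be a lower barrier and $N$ an upper barrier in $\Omega$, and assume (F) or (R). Then either $M\cap N=\varnothing$ or $\Hm^{n-1}(M\cap N)>0$.
\end{theorem}

\subsection{Positivity through the boundary layer}\label{sec:positivity}
We return to the setting of Section~\ref{sec:interior}, with $t$ good.

\begin{lemma}[Crossing a layer of small measure]\label{lem:layer}
If $B=B(x,R)$ is admissible, then $w$ has a positive lower bound on $\Sigma\cap B(x,R/2)$. In particular, it has a positive lower bound on $\Sigma\cap K$ for every compact $K\subset G$.
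\end{lemma}
\begin{proof}
The function $d_\Sigma=\dist(\cdot,S\cup Z)$ is positive on $\Sigma$, and $\Sigma\cap B$ has finite area. Hence the layer $\Sigma\cap B\cap\{d_\Sigma<\theta\}$ has area at most $\varepsilon_0R^n$ for some $\theta>0$. The remaining set $\Sigma\cap\overline B\cap\{d_\Sigma\ge\theta\}$ is compact, so $w\ge k>0$ there. Lemma~\ref{lem:UC} gives $w\ge k/2$ in the smaller ball. A finite cover gives the last assertion.
\end{proof}

\begin{proposition}[Positivity up to the contact set]\label{prop:positive}
Suppose that $\Hm^n(M\cap B_3)<\infty$ or that $\Phi$ is Riemannian. Then, for every good $t$, there is $c(t)>0$ such that $w\ge c(t)$ on $\Sigma_t\cap B_1$.
\end{proposition}
\begin{proof}
In the first case, $\Sigma$ has finite area by Proposition~\ref{prop:family}(iii). Proposition~\ref{prop:capacity} below shows that $B_2$ is admissible, and Lemma~\ref{lem:layer} applies. In the second case, take $\theta$ from Proposition~\ref{prop:riemannian} below. Lemma~\ref{lem:layer} gives a positive lower bound on $\Sigma\cap\overline{B_2}\cap\{d_Z\ge\theta\}$, and that proposition extends it to $\Sigma\cap B_1$.
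\end{proof}

\subsection{Integration across the family}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Suppose that $x_0\in\overline M\cap\overline N\cap\Omega$. Translate and dilate, transforming $\Phi$ and $g$ accordingly, so that $x_0=0$ and $\overline{B_4}\subset\Omega$. Under (F), reflection allows us to assume that $\Hm^n(M\cap B_3)<\infty$. We are then in the setting of Section~\ref{sec:family}. For $c>0$, let $I_c$ be the set of good $t$ such that
\[
 c\int_{\Sigma_t}f\le m_f'(t)\qquad\text{for every }f\in\mathcal F_0.
\]
The monotone family $E_t$ is continuous in $L^1$ outside a countable set of parameters. At its continuity points, $\int_{\Sigma_t}f=\int f\,d|D\mathbf 1_{E_t}|$ is lower semicontinuous in $t$. Thus $I_c$ is measurable. By Proposition~\ref{prop:positive} and \eqref{eq:wvolume}, every good $t$ belongs to some $I_c$. Fix $c>0$ with $|I_c|>0$, and set
\[
 u=\int_{I_c}\mathbf 1_{E_t}\,dt\in L^\infty(G).
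\]
For $f\in\mathcal F_0$, inequality \eqref{eq:volume} gives
\[
 \int f\,d|Du|\le\int_{I_c}\int_{\Sigma_t}f\,d\Hm^n\,dt
 \le\frac1c\int_Im_f'(t)\,dt\le\frac1c\int f\,dx.
\]
Hence $u$ has a locally Lipschitz representative in $B_1\setminus Z$, with $|Du|\le1/c$. Let $x,y\in B_1\setminus Z$. Since $\Hm^n(Z)=0$, almost every translate of the segment $[x,y]$ avoids $Z$. It follows that $|u(x)-u(y)|\le|x-y|/c$.

Now $u=|I_c|$ on $G_M$ and $u=0$ on $G_N$. Therefore
\[
 \dist(M\cap B_1,N\cap B_1)\ge c|I_c|>0,
\]
which contradicts $0\in\overline M\cap\overline N$.
\end{proof}

\begin{lemma}[Null sets are nowhere dense in a barrier]\label{lem:dense}
Let $M$ be a lower or upper barrier in $\Omega$, and let $Z\subset\Omega$ be relatively closed with $\Hm^n(Z)=0$. Then $M\setminus Z$ is dense in $M$.
\end{lemma}
\begin{proof}
By reflection, let $M$ be a lower barrier. Suppose that a closed ball $B\subset\Omega$ centered on $M$ satisfies $M\cap B\subset Z$. Choose $z\notin M$ so close to the center that $z$ has a nearest point $y\in M$ in the interior of $B$. The function $\varphi_0(x)=-|x-z|^2-|x-y|^2$ has a strict maximum on $M$ at $y$, and $D\varphi_0(y)\ne0$.

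Take $\phi_\varepsilon$ from Lemma~\ref{lem:convex} for $K=M\cap B$ and $\Lambda=\varepsilon^{-2}$. The maximum points $y_\varepsilon$ of $\varphi_0+\varepsilon\phi_\varepsilon$ on $K$ tend to $y$, and the gradients there tend to $D\varphi_0(y)$. Ellipticity gives $H[\varphi_0+\varepsilon\phi_\varepsilon](y_\varepsilon)\ge c/\varepsilon-C$. This contradicts Definition~\ref{def:barrier} for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smp}]
Suppose that $Z=M\cap N$ is $\Hm^{n-1}$-null. By Theorem~\ref{thm:separation}, the closures of $M\setminus Z$ and $N\setminus Z$ in $\Omega$ are disjoint. By Lemma~\ref{lem:dense}, these closures are $M$ and $N$.
\end{proof}

\section{Stationary varifolds and other examples}\label{sec:examples}

In this section $\Phi$ is even and $g=0$, so lower and upper barriers coincide. An $n$-varifold $V$ in $\Omega$ is a Radon measure on pairs $(x,\pm\nu)$ with $|\nu|=1$. We write $\spt V\subset\Omega$ for the support of its weight measure. It is \emph{$\Phi$-stationary} if, for every $X\in C_c^1(\Omega;\R^{n+1})$,
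\begin{equation}\label{eq:firstvariation}
 \int\bigl[\Phi_x(x,\nu)\cdot X+\Phi(x,\nu)\dv X-\nu\cdot DX\,\Phi_p(x,\nu)\bigr]\,dV=0.
\end{equation}
The following fact is due to Solomon and White \cite{SW89}; see also \cite{DDH19}. We include the short proof.

\begin{lemma}\label{lem:varifold}
The support of a $\Phi$-stationary varifold is a barrier.
\end{lemma}
\begin{proof}
Suppose that $\varphi|_{\spt V}$ has a local maximum $0$ at $y$, with $D\varphi(y)\ne0$ and $H[\varphi](y)>0$. Subtract $|x-y|^4$ to make the maximum strict. Put $Y=\Phi_p(x,D\varphi)$ and $\zeta=(\varphi+\varepsilon)_+$. For small $\varepsilon$, the field $X=\zeta^2Y$ vanishes near the part of $\spt V$ on a fixed small sphere about $y$, so it can be cut off there. The integrand in \eqref{eq:firstvariation} is $\zeta^2Q_1+2\zeta Q_2$, where $Q_1$ is the integrand for $Y$ and
\[
 Q_2=\Phi(x,\nu)\Phi(x,D\varphi)-(\nu\cdot Y)\bigl(D\varphi\cdot\Phi_p(x,\nu)\bigr).
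\]
Let $\sigma$ be the distance from $\nu$ to $\{\pm D\varphi/|D\varphi|\}$. Homogeneity gives $Q_1=\Phi(x,\nu)H[\varphi]$ when $\sigma=0$, so $Q_1\ge c-C\sigma$ near $y$. Evenness and ellipticity give $|\nu\cdot Y|\le\Phi(x,\nu)-c\sigma^2$, so $Q_2\ge c\sigma^2$. On $\spt V$ we have $\zeta\le\varepsilon$. The integrand is therefore at least
$\zeta^2(c-C\sigma+2c\sigma^2/\varepsilon)\ge c\zeta^2/2$ for small $\varepsilon$, a contradiction.
\end{proof}

\begin{corollary}[Two stationary varifolds]\label{cor:varifolds}
Let $V_1,V_2$ be $\Phi$-stationary $n$-varifolds in $\Omega$. Assume that $\spt V_1$ has locally finite $\Hm^n$-measure or that $\Phi$ is Riemannian.
\begin{enumerate}[label=(\roman*)]
\item If $\Hm^{n-1}(\spt V_1\cap\spt V_2)=0$, then the supports are disjoint.
\item If $\spt V_1$ is connected and $Z\subset\Omega$ is relatively closed with $\Hm^{n-1}(Z)=0$, then $\spt V_1\setminus Z$ is connected.
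\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) follows from Lemma~\ref{lem:varifold} and Theorem~\ref{thm:smp}. For (ii), suppose that $\spt V_1\setminus Z$ is the union of two disjoint nonempty relatively closed sets. Each is a barrier in $\Omega\setminus Z$. Their closures in $\Omega$ are disjoint by Theorem~\ref{thm:separation} and cover $\spt V_1$ by Lemma~\ref{lem:dense}. This contradicts connectedness.
\end{proof}

For an integral varifold $V$, let $\reg V$ be the set of points of $\spt V$ near which $V$ is a multiple of a smooth embedded hypersurface. Put $\sing V=\spt V\setminus\reg V$. The next result is the anisotropic counterpart of the one-sided principle in \cite{Wi14b}, and it needs no separate finiteness assumption.

\begin{corollary}[One-sided contact]\label{cor:onesided}
Let $V$ be a $\Phi$-stationary integral varifold with connected support and $\Hm^{n-1}(\sing V)=0$. Then $\reg V$ is connected. Moreover, let $V'$ be any $\Phi$-stationary varifold whose support lies on one side of $\reg V$ near each point of $\reg V\cap\spt V'$. Then either $\spt V\subset\spt V'$ or the supports are disjoint.
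\end{corollary}
\begin{proof}
The weight of $V$ dominates $\Hm^n$ on $\spt V$, so Corollary~\ref{cor:varifolds} applies. Thus $\reg V$ is connected, and it is dense in $\spt V$. The theorem of \cite{SW89} says that a stationary varifold touching a smooth stationary hypersurface from one side contains that hypersurface near the point of contact. Hence $\reg V\cap\spt V'$ is open and closed in $\reg V$. If it equals $\reg V$, take closures. If it is empty, use Corollary~\ref{cor:varifolds}(i).
\end{proof}

\begin{example}[Anisotropic cones]
Let $\Phi$ be independent of $x$. Any two nonzero $\Phi$-stationary cones with vertex at the origin, one of which has support of locally finite $\Hm^n$-measure, meet in a set of positive $\Hm^{n-1}$-measure. In particular, their links intersect. For area and smooth links, the last assertion is Frankel's theorem on the sphere.
\end{example}

\begin{example}[Minimal hypersurfaces without area bounds]
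Our theorems are local, so they hold on any smooth Riemannian manifold. There, two minimal laminations of codimension one are disjoint or meet in a set of positive $\Hm^{n-1}$-measure. Likewise, two disjoint minimal hypersurfaces, properly embedded in the complement of a closed $\Hm^{n-1}$-null set $Z$, have disjoint closures. Neither finite area near $Z$ nor stationarity across $Z$ is assumed.
\end{example}

\section{Examples delimiting the hypotheses}\label{sec:limits}

\begin{example}[Size of the contact set]
Let $\Phi$ be even and independent of $x$, and let $g=0$. Two nonparallel hyperplanes are barriers whose intersection has locally finite $\Hm^{n-1}$-measure. Their union is stationary and has a disconnected regular set. Thus $\Hm^{n-1}$-nullity cannot be weakened to local finiteness.
\end{example}

\begin{example}[H\"older continuous curvature]
Let $\Phi(p)=|p|$, $x=(x',x_{n+1})$, and $g=-4(n+2)(x_{n+1})_+^{1/2}$. The upward mean curvature of the graph of $|x'|^4$ is at least $-\Delta|x'|^4=-4(n+2)|x'|^2$. Hence $\{x_{n+1}\le0\}$ is a lower barrier and $\{x_{n+1}\ge|x'|^4\}$ is an upper barrier. They meet only at the origin, so H\"older continuity of $g$ is insufficient.
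\end{example}

\begin{remark}[The finiteness assumption]
Hypothesis (F) is used only to give the set $O$ in Proposition~\ref{prop:family} finite perimeter. It holds for the support of a varifold whose upper $n$-density has a locally uniform positive lower bound on that support. We have not proved Theorem~\ref{thm:smp} for a non-Riemannian integrand when both barriers have infinite area.
\end{remark}

\section{Upper contraction at the contact set}\label{sec:verify}

We prove the two estimates used in Proposition~\ref{prop:positive}. The parameter $t$ is good, and only the results of Sections~\ref{sec:geometry} and~\ref{sec:interior} are used. In both proofs we move all derivatives in the flux term onto $\eta_j$, so that \eqref{eq:noflux} applies.

\subsection{Hypersurfaces of finite area}

\begin{proposition}[The contact set has zero capacity]\label{prop:capacity}
If $\Hm^n(\Sigma)<\infty$, then $B_2$ is admissible. Consequently, \eqref{eq:UC} holds in $B_2$.
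\end{proposition}
\begin{proof}
For $\varepsilon>0$ put $F=F_\varepsilon=w/(w+\varepsilon)$. Then
\[
 0<F<1,\qquad F\le\frac F{1-F}=\frac w\varepsilon,\qquad\nabla F=F(1-F)\nabla\log w.
\]
The chain rule and \eqref{eq:super} give
\[
 -LF\ge(c_0|A|^2-C_0)F(1-F)+\frac{2\,a\nabla F\cdot\nabla F}{1-F}.
\]
Fix $\zeta\in C_c^\infty(B_3;[0,1])$ with $\zeta=1$ on $B_2$, and write $\eta=\eta_j$. Then $\zeta\eta$ has compact support in $G$. By Lemma~\ref{lem:integral}(ii) and (iii), all integrals below are finite and the integrations by parts are valid. Multiplication by $\zeta^2\eta^2$ yields
\begin{equation}\label{eq:testF}
\begin{split}
 &\int_\Sigma\zeta^2\eta^2\Bigl(c_0|A|^2F(1-F)+\frac{2\,a\nabla F\cdot\nabla F}{1-F}\Bigr)\\
 &\qquad\le C_0\int_\Sigma(1-F)+\int_\Sigma\eta^2a\nabla F\cdot\nabla(\zeta^2)
 +\int_\Sigma\zeta^2a\nabla F\cdot\nabla(\eta^2).
\end{split}
\end{equation}
By Young's inequality, the second term on the right is at most
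\[
 \int_\Sigma\zeta^2\eta^2\frac{a\nabla F\cdot\nabla F}{1-F}+C\int_\Sigma(1-F).
\]
For the third term, use $|\nabla a|\le C(1+|A|)$ and $|\nabla^2\eta|\le|D^2\eta|+|A||D\eta|$. We obtain
\begin{align*}
 \int_\Sigma\zeta^2a\nabla F\cdot\nabla(\eta^2)
 &=-\int_\Sigma F\dv_\Sigma\bigl(\zeta^2a\nabla(\eta^2)\bigr)\\
 &\le C\int_\Sigma Ff_j+C\int_\Sigma\zeta^2F|A|\,\eta\,|D\eta|\\
 &\le c_0\int_\Sigma\zeta^2\eta^2|A|^2F(1-F)+\frac C\varepsilon\int_\Sigma wf_j.
\end{align*}
The curvature terms in \eqref{eq:testF} now cancel, leaving a bound for $\int\zeta^2\eta^2|\nabla F|^2$. Since also $F^2|\nabla\eta|^2\le wf_j/\varepsilon$, we conclude that
\begin{equation}\label{eq:capacity}
 \int_{\Sigma\cap B_2}|\nabla(F_\varepsilon\eta_j)|^2
 \le C\int_\Sigma\frac\varepsilon{w+\varepsilon}+\frac C\varepsilon\int_\Sigma wf_j.
\end{equation}
Take $\varepsilon=\varepsilon_j=j^{-1}+(\int_\Sigma wf_j)^{1/2}$. By \eqref{eq:noflux}, both $\varepsilon_j$ and the last term in \eqref{eq:capacity} tend to zero. The other term on the right tends to zero by dominated convergence, because $w>0$ and $\Sigma$ has finite area. Moreover, $F_{\varepsilon_j}\eta_j\to1$ pointwise on $\Sigma$.

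Finally, apply Lemma~\ref{lem:integral}(i) with $K=\overline{B_2}\cap\spt\eta_j$. Choose an index $i\ge j$ for which $\int_\Sigma|\nabla\xi_i|^2\le1/j$. The functions $\chi_j=F_{\varepsilon_j}\eta_j\xi_i$ show that $B_2$ is admissible.
\end{proof}

\subsection{Riemannian integrands}
Here the layer near $Z$ is not known to have finite area in $\Sigma$. Its coordinate projections still have small measure, and Lemma~\ref{lem:convex} turns this into a contraction estimate.

\begin{proposition}[Contraction across an ambient layer]\label{prop:riemannian}
Let $\Phi$ be Riemannian. There are $\theta,c>0$, independent of $t$, such that for every $k>0$,
\[
 w\ge k\ \text{ on }\Sigma\cap\overline{B_2}\cap\{d_Z\ge\theta\}
 \quad\Longrightarrow\quad
 w\ge ck\ \text{ on }\Sigma\cap B_1.
\]
\end{proposition}
\begin{proof}
In this proof, $\nabla$, $\dv$, $\Delta$, and integration on $\Sigma$ refer to the induced Riemannian metric, which is uniformly comparable to the Euclidean one. Lemma~\ref{lem:integral}(iii) remains valid with the same proof.

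Let $v$ be the Riemannian normal component of the variation field $w\nu$. The ratio $v/w$ is a smooth positive function of $(x,\nu)$. Hence $v$ is comparable to $w$, it satisfies \eqref{eq:noflux}, and $\nabla\log v$ is square integrable over compact subsets of $G$. The Riemannian mean curvature of $\Sigma_t$ is $g_t$ divided by the volume density of the metric. The classical Jacobi equation, with its nonnegative curvature and source terms discarded, gives
\[
 \Delta v\le C_2v.
\]
Since the mean curvature is bounded, every smooth ambient function $\psi$ satisfies
\begin{equation}\label{eq:laplace}
 \Bigl|\Delta\psi-\sum_{i=1}^nD^2\psi(\tau_i,\tau_i)\Bigr|\le C|D\psi|,
\end{equation}
where $(\tau_i)$ is a Riemannian orthonormal frame of $\Sigma$.

Take $\phi$ from Lemma~\ref{lem:convex} for $K=Z\cap\overline{B_4}$, and set $\psi=2-|x|^2+\phi/4$. Then $\psi\ge3/4$ on $B_1$, $\psi\le3$ everywhere, and $\psi<0$ outside $B_2$. If $\Lambda$ is large, \eqref{eq:laplace} gives $\theta>0$ such that
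\[
 \Delta\psi-C_2\psi\ge1\qquad\text{on }\Sigma\cap B_2\cap\{d_Z<\theta\}.
\]
Multiply $v$ by $C/k$, so that $v\ge3$ on $\Sigma\cap\overline{B_2}\cap\{d_Z\ge\theta\}$. It suffices to prove that $v\ge\psi$.

Put $z=v/\psi$ on $\{v<\psi\}$ and $z=1$ elsewhere on $\Sigma$, and let $F=z-z^2/2$. These functions are locally Lipschitz, as is the field
\[
 Y=\psi_+^2\nabla F=(1-z)(\psi\nabla v-v\nabla\psi).
\]
The set $\{z<1\}$ lies in $B_2\cap\{d_Z<\theta\}$. Therefore, almost everywhere,
\[
 \dv Y=(1-z)(\psi\Delta v-v\Delta\psi)-\psi^2|\nabla z|^2\le-(1-z)v.
\]
Also $|Y|\le C(1+|\nabla\log v|)$. Apply Lemma~\ref{lem:integral}(iii) first to $\eta_jY$ and then to $F\psi_+^2\nabla\eta_j$. Using $0\le F\psi_+\le v$ and \eqref{eq:laplace} for $\eta_j$, we obtain
\[
 \int_\Sigma\eta_j(1-z)v\le\int_\Sigma\langle Y,\nabla\eta_j\rangle
 =-\int_\Sigma F\dv(\psi_+^2\nabla\eta_j)\le C\int_\Sigma vf_j.
\]
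The right-hand side tends to zero by \eqref{eq:noflux}. Fatou's lemma gives $z=1$ on $\Sigma$, that is, $v\ge\psi$.
\end{proof}

\end{document}
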